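\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[all]{xy}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\dtm}{DTM}
\DeclareMathOperator{\datm}{DATM}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\spc}{Spc}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\newcommand{\per}{\mathcal D^{\mathrm{perf}}}
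\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fP}{\mathfrak P}

\begin{document}
\title{tt-geometry of Tate motives over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the tensor triangular spectrum of Tate motives with integer coefficients over every connected quasi-compact and quasi-separated scheme, in particular over every field, and we classify the thick tensor ideals. No vanishing conjecture is assumed. The main step is a rigidity theorem for rational motives, valid up to tensor nilpotence. It implies that the spectrum of rational Tate motives over any field is a point, as had been conjectured, and that every element of positive degree in the algebraic $K$-theory of a regular noetherian ring is nilpotent.
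\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Motives are far too intricate to be listed up to isomorphism. A more realistic question is when one motive can be built from another by cones, shifts, direct summands and tensor products, that is, when it lies in the thick tensor ideal (\emph{tt-ideal}) which the other generates. By Balmer's theory~\cite{balmer-spectrum}, to answer this question in a tensor triangulated category $\T$ is to compute a space, the \emph{tt-spectrum} $\spc(\T)$. The first motivic category to consider is that of Tate motives, $\dtm(S;\Lambda)$. It is generated by the twists $\Lambda(n)$, and its morphisms are the motivic cohomology of the base~$S$.

Let us review what is known, all of it for $S$ the spectrum of a field~$F$. Peter~\cite{peter} showed that the tt-spectrum of $\dtm(F;\Q)$ is a point if the rational motivic cohomology of $F$ satisfies certain vanishing hypotheses, as it does when $F$ is algebraic over its prime field. Gallauer computed the tt-spectrum of filtered modules~\cite{gallauer-fmod}, and combined this with Peter's theorem to obtain the tt-spectrum of integral Tate motives over $\overline\Q$ and $\overline\F_p$~\cite{gallauer-tate}. Balmer and Gallauer~\cite{bg-real} treated the real algebraic numbers. Recently, Schemeil and Sparks~\cite{ss} settled the case of coefficients in $\F_\ell$, for all fields of characteristic different from~$\ell$.

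What has stood in the way of integral results for other fields is the rational part. The groups $H^{i,n}(F;\Q)$ are largely unknown. For $F=\mathbb C$ they are uncountable in infinitely many degrees, and the Beilinson--Soul\'e conjecture, which would place them in degrees $i>0$ for $n>0$, is open. That $\spc(\dtm(F;\Q))$ is nevertheless always a point is stated as a conjecture in~\cite[\S1.2]{ss}, and the integral results there are conditional on it. Our first theorem proves this conjecture.

\begin{thm*}[\ref{rational}]
Let $F$ be any field. A morphism in $\dtm(F;\Q)$ which vanishes on the graded pieces of the weight filtration is $\otimes$-nilpotent. Every non-zero object generates $\dtm(F;\Q)$ as a tt-ideal.
\end{thm*}

With this in hand we solve the classification problem for integral Tate motives, at all primes including the residue characteristics, and over schemes as well as fields. We write $S_r$ for the real spectrum of~$S$.

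\begin{thm*}[\ref{main}]
Let $S$ be a connected, quasi-compact and quasi-separated scheme. The tt-spectrum of $\dtm(S;\Z)$ consists of a point $\fm_0$, a point $\fm_\ell$ for each prime number $\ell$, a point $\fe_\ell(c)$ for each connected component $c$ of $S[1/\ell]$, and two points $\fr(d)$, $\ft(d)$ for each connected component $d$ of~$S_r$. Specializations go upward in the diagram
\[
\xymatrix@R=1.6em@C=1.6em{
&\fm_2&\fm_3&\cdots&\fm_\ell&\cdots\\
\fr(d)\ar@{-}[ur]&\fe_2(c)\ar@{-}[u]&\fe_3(c)\ar@{-}[u]&\cdots&\fe_\ell(c)\ar@{-}[u]&\cdots\\
\ft(d)\ar@{-}[u]\ar@{-}[ur]&&&\fm_0\ar@{-}[ull]\ar@{-}[ul]\ar@{-}[ur]}
\]
where $\ft(d)$ is joined to $\fe_2(c)$ if $d$ maps into~$c$.
\end{thm*}

The topology is described in Theorem~\ref{main}, and the tt-ideals are listed in Corollary~\ref{classification}. For example, the space found by Gallauer for $\overline\Q$ is also the answer for $\mathbb C$, for $\Q_p$, and for every connected complex variety. For $\spec(\Z)$, $\Q$ and $\mathbb R$ there are exactly two more points. Over a field we also reduce the integral tt-spectrum of Artin--Tate motives to its counterparts with finite coefficients (Corollary~\ref{artin-tate}).

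Here is the idea behind the first theorem. Suslin~\cite{suslin} proved that $K$-theory with finite coefficients is unchanged by extensions of algebraically closed fields, by showing that any two points of a connected curve induce the same specialization map. This is false rationally, but we show that it remains true \emph{up to nilpotence} (Section~\ref{sec:rigidity}). For algebraic cycles, such a statement is the theorem of Voevodsky~\cite{voevodsky-nil} and Voisin~\cite{voisin} that algebraically trivial cycles are smash nilpotent. We need it for morphisms between mixed motives which themselves vary along the curve, so that the two specializations cannot be subtracted. However, they become isomorphic after tensoring with the motivic torsor of paths between the two points, which is a bar construction as in~\cite{dg}. We observe that the unit of this torsor is a colimit of maps whose fibers are \emph{odd} in the sense of Kimura~\cite{kimura}. By an argument of his, tensoring with the torsor can then only kill $\otimes$-nilpotent morphisms. This takes us from $F$ down to $\overline\Q$ or $\overline\F_p$, where the computations of Borel and Quillen are available. The rigidity theorem is not special to Tate motives, see Corollary~\ref{rigidity-spc}.

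Fields are dealt with in Section~\ref{sec:field}. In Section~\ref{sec:reduction} we pass to schemes of finite type over $\Z$, using the localization triangle and Bachmann's theorem on real \'etale realization~\cite{bachmann}. The general case follows from the continuity of tt-spectra established in~\cite{gallauer-fmod}.

We end with an application whose statement involves neither motives nor tt-geometry. Nishida proved that all elements of positive degree in the stable homotopy ring of spheres are nilpotent, and Blumberg and Mandell~\cite{bm} proved the same for the algebraic $K$-theory of the sphere spectrum.

\begin{thm*}[\ref{nishida}]
Let $X$ be a regular noetherian scheme, for instance the spectrum of a field. Every element of $K_n(X)$, $n>0$, is nilpotent. The same holds for the homotopy $K$-theory of any quasi-compact and quasi-separated scheme, in all degrees $n\neq0$.
\end{thm*}

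The first statement fails for singular rings (Remark~\ref{singular}). There is a similar theorem for integral motivic cohomology (Corollary~\ref{motivic-nil}).

\section*{Conventions}

Schemes are quasi-compact and quasi-separated, connected schemes are non-empty, and $\ell$ is a prime number. We use the language of~\cite{balmer-spectrum,balmer-sss}. Thus $\langle a\rangle$ is the tt-ideal generated by $a$, the open set $U(a)=\{\fP\mid a\in\fP\}$ is the complement of $\supp(a)$, and $\fP\leadsto\mathfrak Q$ means $\mathfrak Q\subset\fP$. A prime \emph{lies over $\ell$} if it belongs to $\supp(\cone(\ell))$, and \emph{over $0$} if there is no such~$\ell$. A tt-functor $\Phi$ \emph{detects nilpotence} if $\Phi(f)=0$ implies $f^{\otimes m}=0$ for some~$m$. By duality it suffices to test this on morphisms with domain~$\one$.

We will use the following facts about small rigid tt-categories.
\begin{itemize}
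\item[(T1)] If $\Phi$ detects nilpotence then $\spc(\Phi)$ is surjective \cite[1.3]{balmer-surj}.
\item[(T2)] If $\Phi$ has a right adjoint $\Psi$ then the image of $\spc(\Phi)$ is $\supp(\Psi(\one))$ \cite[1.7]{balmer-surj}.
\item[(T3)] $\spc$ takes filtered colimits to limits \cite[\S8]{gallauer-fmod}.
\item[(T4)] As in any spectral space, the constructible topology on $\spc(\T)$ is compact Hausdorff. A subset is closed (respectively, Thomason) if and only if it is stable under specialization and closed (respectively, open) for the constructible topology.
\end{itemize}
For $x\colon\one\to u$ with $u$ invertible we write $\T[x^{-1}]=\T/\langle\cone(x)\rangle$. Its graded hom groups are obtained from those of $\T$ by inverting~$x$, and its tt-spectrum is $U(\cone(x))$ \cite[\S3]{balmer-sss}.

\section{Category of Tate motives}
\label{sec:tate}

In this section we fix our model for motives, list the known results we rely on, and prove a few lemmas of a formal nature.

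Let $\Lambda$ be one of $\Z$, $\Q$, $\F_\ell$, and let $H\Z\in\SH(\Z)$ be Spitzweck's motivic cohomology spectrum~\cite{spitzweck}. For a scheme $S$, we denote by $\DM(S;\Lambda)$ the $\infty$-category of modules in $\SH(S)$ over the pullback of $H\Z\otimes_\Z\Lambda$. It is stable, $\Lambda$-linear and presentably symmetric monoidal, with compact unit. The thick subcategory generated by the twists $\Lambda(n)$, $n\in\Z$, is the rigid tt-category $\dtm(S;\Lambda)$, and
\[
H^{i,n}(S;\Lambda)=\hom(\Lambda(0),\Lambda(n)[i]).
\]
Over a field $F$ this is the usual subcategory of Voevodsky's motives. Adding the twisted motives of finite separable extensions to the generators gives the rigid tt-category $\datm(F;\Lambda)$ of Artin--Tate motives. The following facts are known.

\begin{itemize}
\item[(M1)] \emph{Localization.} For a closed immersion $i$ with quasi-compact open complement $j$ there is a triangle $j_!j^*\to\mathrm{id}\to i_*i^*$, and $j_!$ satisfies the projection formula.
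\item[(M2)] \emph{Continuity.} If $S=\varprojlim S_\alpha$ is a cofiltered limit with affine transition maps, then $\hom_S(M,N)=\varinjlim\hom_{S_\alpha}(M,N)$ for $M,N$ defined at some stage and $M$ compact. In particular $\dtm(S;\Lambda)=\varinjlim\dtm(S_\alpha;\Lambda)$. Both (M1) and (M2) hold in $\SH$ \cite[Appendix C]{hoyois} and hence in $\DM$.
\item[(M3)] If $V$ is a smooth connected variety over a field, or the spectrum of $\Z$ or of a discrete valuation ring, then $H^{*,*}(V;\Lambda)$ is given by Bloch's cycle complexes~\cite{spitzweck}. So $H^{*,n}(V;\Lambda)=0$ for $n<0$, and $H^{*,0}(V;\Lambda)$ is $\Lambda$ in degree~$0$. For a field, $H^{i,n}=0$ if $i>n$.
\item[(M4)] For a field $F$ with $\ell\in F^\times$ there is an \'etale realization tt-functor $\re$ from $\dtm(F;\F_\ell)$ to the bounded derived category of discrete Galois modules over~$\F_\ell$. It induces $H^{i,n}(F;\F_\ell)\cong H^i(F,\mu_\ell^{\otimes n})$ for $i\leq n$ \cite{voevodsky-bk}. If $V$ is a separably closed field or a strictly henselian discrete valuation ring, with $\ell\in V^\times$, then $H^{*,*}(V;\F_\ell)=\F_\ell[\zeta]$, where $\zeta\in H^{0,1}$ is the class of a primitive $\ell$th root of unity \cite[1.2]{geisser}.
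\item[(M5)] For a field $F$ of characteristic $\ell$, we have $H^{i,n}(F;\F_\ell)=0$ if $i\neq n$, the group $H^{n,n}(F;\F_\ell)$ embeds into $\Omega^n_F$, and $K_*(F)$ has no $\ell$-torsion~\cite{gl}.
\item[(M6)] For an algebraic field extension $F'/F$, the pullback $\DM(F;\Q)\to\DM(F';\Q)$ is faithful on compact objects. (By (M2) one may assume $F'/F$ finite. Separable extensions have a transfer, and purely inseparable ones induce equivalences \cite[14.3.3]{cd}.)
\end{itemize}

Two classes will play a role. One is $\rho\in H^{1,1}(\Z;\Z)$, the class of the unit~$-1$. The other is a power of the Bott element.

\begin{lem}\label{bott}
There is a class $\beta\in H^{0,\ell-1}(\Z;\F_\ell)$ which vanishes on $\spec(\F_\ell)$ and restricts to $\zeta^{\ell-1}$ on every $V$ as in \textup{(M4)}.
\end{lem}
\begin{proof}
The element $\zeta^{\otimes(\ell-1)}$ does not depend on the choice of $\zeta$, so it defines a class over $\Q$ by (M4). By (M4) and (M5), fields have no mod-$\ell$ motivic cohomology in negative degrees. The localization sequence for cycle complexes therefore extends the class to~$\Z$. It vanishes on $\spec(\F_\ell)$ by (M5). The last property holds for separably closed fields of characteristic~$0$. It passes from the separable closure of the fraction field of a strictly henselian discrete valuation ring to the ring itself, and from there to the residue field. Applied to the strict henselizations of $\Z$ this gives it for all separably closed fields, and then for all~$V$.
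\end{proof}

Next we recall the weight filtration, cf.~\cite[\S1]{levine}. Let $\T_{>n}$ and $\T_{\leq n}$ be the thick subcategories of $\dtm(V;\Lambda)$ generated by the $\Lambda(a)$ with $a>n$ and $a\leq n$, respectively.

\begin{lem}\label{gr}
For $V$ as in \textup{(M3)} there is a conservative tt-functor
\[
\gr\colon\dtm(V;\Lambda)\to\per(\Lambda),
\]
compatible with change of coefficients and with pullback between such schemes. It kills $H^{i,n}(V;\Lambda)$ for $(i,n)\neq(0,0)$. If $f\colon\one\to N$ satisfies $\gr(f)=0$ then $f$ factors through an object of $\T_{>0}$.
\end{lem}
\begin{proof}
By (M3) we have $\hom(\T_{>n},\T_{\leq n})=0$. Hence the objects $M$ sitting in a triangle $M_{>n}\to M\to M_{\leq n}$ with outer terms in $\T_{>n}$ and $\T_{\leq n}$ form a thick subcategory, which must be everything, and the triangle is unique and functorial. This gives a finite filtration of $M$ with graded pieces $\gr_nM=(M_{>n-1})_{\leq n}$. The latter lie in the thick subcategory generated by $\Lambda(n)$, which is $\per(\Lambda)$ by (M3). Set $\gr=\oplus_n\gr_n$. Conservativity follows from the finiteness of the filtration, and the compatibilities from its uniqueness. The filtration is multiplicative, so there are natural maps $\gr_aM\otimes\gr_bN\to\gr_{a+b}(M\otimes N)$. Their sum is invertible on generators and hence in general. The claim about $H^{i,n}$ is clear. The last one follows from $\hom(\one,N_{\leq0})=\hom(\one,\gr_0N)$.
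\end{proof}

\begin{lem}\label{pointwise}
Let $S$ be a noetherian scheme. We work in $\SH(S)$ or $\DM(S;\Lambda)$.
\begin{enumerate}
\item If a morphism $f$ vanishes on a closed subscheme and $g$ vanishes on its open complement, then $f\otimes g=0$.
\item A morphism $f\colon\one\to N$ is $\otimes$-nilpotent if it is so over each residue field of~$S$. Likewise, for a ring object $E$, an element of $\hom(\one[n],E)$ is nilpotent if it is so over each residue field.
\end{enumerate}
\end{lem}
\begin{proof}
By (M1), $f$ factors through an object $j_!A$ and $g$ through an object $i_*B$, and $j_!A\otimes i_*B=j_!(A\otimes j^*i_*B)=0$. For (2) we argue by noetherian induction, and by (M1) we may assume $S$ reduced and non-empty. Some power of the morphism or element vanishes at a generic point, hence by (M2) on a non-empty open subset. By induction another power vanishes on the complement. Now apply (1).
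\end{proof}

Let $\gamma^*\colon\DM(S;\Z)\to\DM(S;\F_\ell)$ be the change of coefficients and $\gamma_*$ its right adjoint. Both commute with pullback and preserve (Artin--)Tate motives, and $\gamma_*\one=\cone(\ell)$.

\begin{lem}\label{mod-ell}
Let $F$ be a field and $N\in\datm(F;\F_\ell)$. Then $\gamma^*\gamma_*N$ and $N$ generate the same thick subcategory.
\end{lem}
\begin{proof}
The triangle of bimodules $\F_\ell[1]\to\F_\ell\otimes^{\mathrm L}_\Z\F_\ell\to\F_\ell$ exhibits $\gamma^*\gamma_*N$ as the fiber of a morphism $\chi\colon N\to N[2]$. By (M3), $\hom(N,N[i])=0$ for $i\gg0$. Thus some iterate $\chi^m$ is zero, and $N$ is a summand of its fiber. That fiber is an iterated extension of shifts of $\gamma^*\gamma_*N$.
\end{proof}

Finally, we record the standard way of passing from nilpotence to tt-ideals. For an object $M$ of a rigid tt-category, complete the evaluation to a triangle
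\[
M^\vee\otimes M\to\one\xrightarrow{f_M}N_M.
\]

\begin{lem}\label{generation}
If $f_M^{\otimes m}\otimes C=0$ for some $m$ then $C\in\langle M\rangle$. If $\Phi$ is a tt-functor to the perfect complexes over a field and $\Phi(M)\neq0$, then $\Phi(f_M)=0$.
\end{lem}
\begin{proof}
By the octahedral axiom $\cone(f_M^{\otimes m})\in\langle M\rangle$, and under the assumption $C[1]$ is a summand of $\cone(f_M^{\otimes m})\otimes C$. Over a field, the evaluation of a non-zero perfect complex is split surjective.
\end{proof}

\section{Main result}
\label{sec:main}

All primes of $\dtm(S;\Z)$ will be obtained by restricting a motive to a point and asking for the vanishing of a cohomology theory.

\begin{dfn}\label{primes}
Let $s\colon\spec(F)\to S$ be a point with values in a field. To a ring object $A$ in $\DM(F;\Z)$ we attach the tt-ideal $\{M\in\dtm(S;\Z)\mid s^*M\otimes A=0\}$. We name it as follows:
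\[
\begin{array}{c|ccccc}
A&\Q&\F_\ell&\F_\ell[\beta^{-1}]&\F_2[\rho^{-1}]&\F_2[\rho^{-1},\beta^{-1}]\\\hline
\text{tt-ideal}&\fm_0(s)&\fm_\ell(s)&\fe_\ell(s)&\fr(s)&\ft(s)
\end{array}
\]
In the third case we require $\ell\in F^\times$, and in the last two that $F$ be real closed.
\end{dfn}

Recall that the real spectrum $S_r$ is the spectral space of pairs consisting of a point of $S$ and an ordering of its residue field~\cite{scheiderer}. A point with values in a real closed field determines a point of~$S_r$. The set $\pi_0$ of connected components of a spectral space is profinite, and there is a canonical map $\pi_0(S_r)\to\pi_0(S[1/2])$.

\begin{thm}\label{main}
Let $S$ be a connected scheme.
\begin{enumerate}
\item The tt-ideals of Definition~\ref{primes} are prime. The primes $\fm_0(s)$ and $\fm_\ell(s)$ do not depend on~$s$. The prime $\fe_\ell(s)$ only depends on the component $c\in\pi_0(S[1/\ell])$ of $s$, and $\fr(s)$, $\ft(s)$ only depend on its component $d\in\pi_0(S_r)$. Each prime of $\dtm(S;\Z)$ occurs exactly once in the resulting list
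\[
\fm_0,\qquad\fm_\ell,\qquad\fe_\ell(c),\qquad\fr(d),\qquad\ft(d).
\]
\item The specialization order is generated by
\[
\fm_0\leadsto\fm_\ell,\qquad\fm_0\leadsto\fe_\ell(c)\leadsto\fm_\ell,\qquad\ft(d)\leadsto\fr(d)\leadsto\fm_2,
\]
together with $\ft(d)\leadsto\fe_2(c)$ whenever $d$ maps to~$c$.
\item A subset $Z\subset\spc(\dtm(S;\Z))$ is closed if and only if it is stable under specialization, its preimages under the maps $\fe_\ell$, $\fr$, $\ft$ are closed, and it either contains $\fm_0$ or lies over finitely many prime numbers.
\end{enumerate}
\end{thm}

The following three assertions, for $S$ connected and \emph{of finite type over $\Z$}, will be established in Section~\ref{sec:reduction}.
\begin{itemize}
\item Every prime is of the form given in Definition~\ref{primes} (Proposition~\ref{exhaust}).
\item These tt-ideals are prime and depend on $s$ only as stated (Proposition~\ref{constant}).
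\item The list has no repetitions, and part (2) holds (Proposition~\ref{separate}).
\end{itemize}
We grant them for the moment.

\begin{proof}[Proof of Theorem~\ref{main}]
Write $S=\varprojlim S_\alpha$ with $S_\alpha$ of finite type over $\Z$ and affine transition maps \cite[C.9]{tt}. Replacing $S_\alpha$ by the component which contains the image of $S$, we may assume it connected. By (M2) and (T3),
\[
X:=\spc(\dtm(S;\Z))=\varprojlim\spc(\dtm(S_\alpha;\Z)),
\]
and the specialization order and constructible topology on $X$ are the limits of those at the finite stages. Each tt-ideal of Definition~\ref{primes} pulls back to the one of the same name on~$S_\alpha$. Open and closed subsets of a cofiltered limit of spectral spaces descend to a finite stage, so
\[
\pi_0(S[1/\ell])=\varprojlim\pi_0(S_\alpha[1/\ell]),\qquad\pi_0(S_r)=\varprojlim\pi_0((S_\alpha)_r).
\]
Parts (1) and (2) for $S$ thus follow from the same statements for the~$S_\alpha$.

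The sets $\pi_0(S_\alpha[1/\ell])$ and $\pi_0((S_\alpha)_r)$ are finite, the latter because real algebraic varieties have finitely many components. It follows that, in the constructible topology, $X_\ell=\supp(\cone(\ell))$ is the topological sum of $\{\fm_\ell\}$, of $\pi_0(S[1/\ell])$ and, if $\ell=2$, of two copies of $\pi_0(S_r)$. In that topology the $X_\ell$ are open and closed in the compact Hausdorff space $X$, and the complement of their union is $\{\fm_0\}$. Hence $X$ is the one-point compactification of $\coprod_\ell X_\ell$, and (3) follows from (T4).
\end{proof}

\begin{cor}\label{classification}
Let $S$ be a connected scheme. The map $Y\mapsto\{M\mid\supp(M)\subset Y\}$ is an inclusion preserving bijection between
\begin{itemize}
\item subsets $Y$ of the list in Theorem~\ref{main} which are stable under specialization and whose preimages under the maps $\fe_\ell$, $\fr$, $\ft$ are open, and
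\item tt-ideals in $\dtm(S;\Z)$.
\end{itemize}
For $S$ of finite type over $\Z$ the openness condition is automatic.
\end{cor}
\begin{proof}
If a subset stable under specialization contains $\fm_0$ then it contains $X_\ell$ for all odd~$\ell$. By (T4) and the preceding proof, the subsets in question are therefore the Thomason subsets. In a rigid tt-category these classify all tt-ideals \cite[4.10]{balmer-spectrum}.
\end{proof}

\section{Rigidity up to nilpotence}
\label{sec:rigidity}

This section contains the main new argument, and its first half is purely categorical. Let $\CC$ be a stable, $\Q$-linear, presentably symmetric monoidal $\infty$-category with compact unit. Following Kimura~\cite{kimura}, an object $W$ is \emph{odd} if $\Sym^mW=0$ for some $m\geq1$, and \emph{even} if $\bigwedge^mW=0$ for some $m\geq1$. We need the following standard properties \cite{kimura,mazza}.
\begin{itemize}
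\item The shift exchanges odd and even objects, since $\Sym^m(W[1])=(\bigwedge^mW)[m]$.
\item The dual of a dualizable odd object is odd.
\item A tensor product of even objects is even.
\item An extension of even objects $W'$, $W''$ is even, since its $m$th exterior power is filtered with graded pieces $\bigwedge^iW'\otimes\bigwedge^{m-i}W''$. The same goes for odd objects.
\end{itemize}
We also use Kimura's observation \cite[6.1]{kimura} that any morphism $\xi\colon W\to\one$ with $W$ odd is $\otimes$-nilpotent. Indeed, $\xi^{\otimes m}$ is invariant under permutations of the factors, so it factors through $\Sym^mW$.

\begin{pro}\label{paths}
Let $B$ be a commutative algebra in $\CC$ such that the cofiber $\overline B$ of $\one\to B$ is odd, and let $a,b\colon B\to\one$ be two morphisms of commutative algebras. Let $f$ be a morphism between dualizable $B$-modules. If $f\otimes_{B,a}\one=0$ then $f\otimes_{B,b}\one$ is $\otimes$-nilpotent.
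\end{pro}
\begin{proof}
Write $g\colon M\to N$ for $f\otimes_{B,b}\one$. The object $M\in\CC$ is dualizable and therefore compact. Let $P=\one\otimes_B\one$ be the pushout of $a$ and $b$ in commutative algebras, with unit $u\colon\one\to P$. Then $ua\simeq ub$ as morphisms of algebras, so that
\[
P\otimes g\;\cong\;P\otimes_Bf\;\cong\;P\otimes(f\otimes_{B,a}\one)=0.
\]
In particular $u\otimes g\colon M\to P\otimes N$ is zero.

As an object of $\CC$, the algebra $P$ is the geometric realization of the bar construction $[n]\mapsto B^{\otimes n}$, in which the degeneracies insert the unit of~$B$ \cite[\S4.4.2]{lurie}. Let $\one=P_0\to P_1\to\cdots$ be its skeleta, and $u_n\colon\one\to P_n$ the canonical maps. The colimit of the $u_n$ is~$u$. The quotient $P_n/P_{n-1}$ is the $n$-fold shift of the non-degenerate summand of $B^{\otimes n}$ \cite[\S1.2.4]{lurie}. Since $B\cong\one\oplus\overline B$, this reads
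\[
P_n/P_{n-1}\cong(\overline B[1])^{\otimes n}.
\]
These objects are even, and hence so is $P_n/P_0$. In other words, the fiber $\xi_n\colon W_n\to\one$ of $u_n$ has odd domain, and $\xi_n$ is $\otimes$-nilpotent.

By compactness of $M$ there is an $n$ such that $u_n\otimes g=(u_n\otimes N)\circ g$ is zero. Then $g$ factors through $\xi_n\otimes N\colon W_n\otimes N\to N$. So $g^{\otimes m}$ factors through $\xi_n^{\otimes m}\otimes N^{\otimes m}$, which vanishes for large~$m$.
\end{proof}

For the rest of the section, fix an algebraically closed field $k$ and a thick subcategory $\K\subset\DM(k;\Q)$ of dualizable objects which contains $\one$ and is closed under tensor products and duals. For a $k$-scheme $X$, let $\K_X\subset\DM(X;\Q)$ be the thick subcategory generated by the pullbacks of objects of~$\K$. It is a rigid tt-category. If $\K=\dtm(k;\Q)$ then $\K_X=\dtm(X;\Q)$.

\begin{lem}\label{curve}
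Let $F/k$ be an algebraically closed extension, $p\colon U\to\spec(F)$ a smooth connected affine curve, and $a,b\in U(F)$. If a morphism $f$ in $\K_U$ satisfies $a^*f=0$, then $b^*f$ is $\otimes$-nilpotent.
\end{lem}
\begin{proof}
Take $\CC=\DM(F;\Q)$ and $B=p_*\one$. Then $\overline B$ is the dual of the reduced motive $\widetilde M(U)$. Let $C$ be the smooth compactification of $U$, with $r\geq1$ points at infinity. We have $\widetilde M(C)=M_1(C)\oplus\Q(1)[2]$ and a Gysin triangle
\[
\widetilde M(U)\to\widetilde M(C)\to\Q(1)[2]^{\oplus r},
\]
in which the summand $\Q(1)[2]$ maps diagonally. Cancelling it, we see that $\widetilde M(U)$ is an extension of $M_1(C)$ by $\Q(1)[1]^{\oplus(r-1)}$. The motive $M_1(C)$ is odd by \cite[4.2]{kimura}, and $\Q(1)[1]$ is odd because $\bigwedge^2\Q(1)=0$. Hence $\overline B$ is odd.

Consider the symmetric monoidal functor
\[
\Phi\colon\mathrm{Mod}_B(\CC)\to\DM(U;\Q),\qquad N\mapsto p^*N\otimes_{p^*B}\one,
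\]
defined using the counit $p^*B\to\one$. It takes $B\otimes M$ to $p^*M$. For dualizable $M,M'$ the projection formula gives
\[
\hom_B(B\otimes M,B\otimes M')=\hom(M,p_*p^*M')=\hom(p^*M,p^*M').
\]
So $\Phi$ restricts to an equivalence between the thick subcategory generated by the $B\otimes M$, $M\in\K_F$, and~$\K_U$. Moreover, $a^*\Phi$ is extension of scalars along the morphism of algebras $B=a^*p^*B\to\one$, and similarly for~$b$. We conclude by Proposition~\ref{paths}.
\end{proof}

\begin{thm}\label{rigidity}
Let $X$ be an integral affine $k$-scheme of finite type and $x\in X(k)$. Then $x^*\colon\K_X\to\K$ detects nilpotence.
\end{thm}
\begin{proof}
Let $f\colon\one\to N$ satisfy $x^*f=0$. By Lemma~\ref{pointwise} and (M6), it suffices to show that $y^*f$ is $\otimes$-nilpotent for every $y\in X(F)$, where $F/k$ is algebraically closed. This is clear if $y=x_F$. Otherwise, the two points $x_F$ and $y$ of the irreducible variety $X_F$ lie on an irreducible closed curve \cite[\S6]{mumford}. Its normalization $U$ is a smooth connected affine curve over $F$, with points $a,b$ above $x_F,y$. Apply Lemma~\ref{curve} to the pullback of $f$ to~$U$.
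\end{proof}

\begin{cor}\label{rigidity-spc}
For every field extension $F/k$, base change induces a homeomorphism $\spc(\K_F)\xrightarrow{\sim}\spc(\K)$.
\end{cor}
\begin{proof}
For $X$ and $x$ as in the Theorem, $\spc(x^*)$ is a continuous section of $\spc(\K_X)\to\spc(\K)$, and it is surjective by (T1). So both maps are homeomorphisms. Now let $X$ run through the spectra of the finitely generated $k$-subalgebras of $F$, and use (M2) and (T3).
\end{proof}

\section{The case of a field}
\label{sec:field}

We start with rational coefficients.

\begin{thm}\label{rational}
For every field $F$, the functor $\gr\colon\dtm(F;\Q)\to\per(\Q)$ detects nilpotence. The only proper tt-ideal of $\dtm(F;\Q)$ is $0$, and the same is true of $\datm(F;\Q)$.
\end{thm}
\begin{proof}
Let $f\colon\one\to N$ satisfy $\gr(f)=0$, and let $k$ be the algebraic closure of the prime field of~$F$.

Suppose first that $F=k$, which is the situation of~\cite{peter}. By the theorems of Borel~\cite{borel} and Quillen~\cite{quillen}, $H^{i,n}(k;\Q)=0$ unless $(i,n)=(0,0)$, or $i=1$ and $n>0$. By \cite[\S1]{levine}, $\dtm(k;\Q)$ therefore has a bounded t-structure whose heart consists of the iterated extensions of the~$\Q(n)$. The heart is closed under tensor products and $\gr$ is faithful on it. We have $\hom(M,M'[i])=0$ for $M,M'$ in the heart and $i\geq2$, so $N=\oplus_iN_i[i]$ with $N_i$ in the heart. The only possible components of $f$ are $f_0\colon\one\to N_0$ and $f_1\colon\one\to N_1[1]$, and $f_0=0$ by faithfulness. Then $f^{\otimes2}$ factors through a morphism $\one\to N_1^{\otimes2}[2]$, hence is zero.

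In general, we may assume $k\subset F$ by (M6). The field $F$ is the filtered union of its smooth $k$-subalgebras. By (M2), $f$ is the pullback of a morphism $f_X$ in $\dtm(X;\Q)$, where $X$ is the spectrum of one of them. Choose $x\in X(k)$. By Lemma~\ref{gr},
\[
\gr(x^*f_X)=\gr(f_X)=\gr(f)=0.
\]
The first case shows $x^*(f_X^{\otimes2})=0$. By Theorem~\ref{rigidity}, $f_X$ is $\otimes$-nilpotent, and hence so is~$f$.

If $M\neq0$ then $\gr(M)\neq0$, and Lemma~\ref{generation} now gives $\one\in\langle M\rangle$. Finally, $\datm(F;\Q)\to\dtm(\overline F;\Q)$ is faithful by (M6). By (T1), $0$ is thus the only prime of $\datm(F;\Q)$, and every proper tt-ideal is contained in a prime.
\end{proof}

\begin{cor}\label{over-zero}
For every field $F$, the only prime over $0$ in $\dtm(F;\Z)$, or in $\datm(F;\Z)$, is the kernel $\fm_0$ of $-\otimes\Q$.
\end{cor}
\begin{proof}
Such a prime comes from the central localization at $\Z\smallsetminus0$. This localization embeds fully faithfully into the category with rational coefficients, and (T1) applies.
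\end{proof}

We turn to finite coefficients. For $\ell\in F^\times$, the next two results are contained in the work of Schemeil and Sparks \cite[Theorem A, Corollary B]{ss}, which extends \cite{gallauer-tate,bg-real}. We include a short proof, which also covers the characteristic. Like theirs, it distinguishes cases according to the invertibility of $\beta$ and~$\rho$.

\begin{lem}\label{are-primes}
The tt-ideals of Definition~\ref{primes} are prime. The primes $\fm_0(s)$, $\fm_\ell(s)$ and $\fe_\ell(s)$ only depend on the image of $s$ in~$S$. For a real closed field $R$, the only primes of $\dtm(R;\F_2)[\rho^{-1}]$ are $0$ and $\langle\cone(\beta)\rangle$.
\end{lem}
\begin{proof}
By Lemma~\ref{gr}, $\fm_0(s)$ and $\fm_\ell(s)$ are the kernels of the tt-functors $\gr(s^*-)\otimes\Q$ and $\gr(s^*-)\otimes\F_\ell$. By (M4), $\re$ induces a fully faithful functor on $\dtm(F;\F_\ell)[\beta^{-1}]$. So $\fe_\ell(s)$ is the kernel of the tt-functor to $\per(\F_\ell)$ which takes the \'etale realization at $s$ and forgets the Galois action. These kernels are prime and unchanged by field extensions.

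By (M4), $H^{*,*}(R;\F_2)=\F_2[\beta,\rho]$. Hence $\dtm(R;\F_2)[\rho^{-1}]$ is generated by its unit, whose graded endomorphism ring is the polynomial ring on $t=\beta/\rho$. Realizing the decomposition of $\hom(\one,M[*])$ into cyclic modules, one sees that each object $M$ is a finite sum of shifts of $\one$ and of objects $\cone(t^n)$. As $\langle\cone(t^n)\rangle=\langle\cone(\beta)\rangle$, there are exactly two proper tt-ideals. Both are prime, since every tt-ideal is an intersection of primes. Their preimages are $\fr(s)$ and~$\ft(s)$.
\end{proof}

\begin{pro}\label{field-primes}
Let $F$ be a finitely generated field. Every prime of $\dtm(F;\Z)$ is of the form given in Definition~\ref{primes}.
\end{pro}
\begin{proof}
Primes over $0$ are covered by Corollary~\ref{over-zero}. By (T2), a prime over $\ell$ is the preimage under $\gamma^*$ of a prime $\fP$ in $\T=\dtm(F;\F_\ell)$. We determine~$\fP$.

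Call $C\in\T$ \emph{bounded} if $\hom(\one,C(n)[*])=0$ for $n\gg0$. We claim that a bounded object lies in $\langle M\rangle$ for every $M\neq0$. Indeed, by Lemmas~\ref{gr} and~\ref{generation}, $f_M^{\otimes m}$ factors through some $N\in\T_{>m-1}$. As $C$ is built from finitely many twists, $\hom(C,N\otimes C)=0$ if $m$ is large. Thus $f_M^{\otimes m}\otimes C=0$ and the claim follows. In particular, \emph{a prime which misses a bounded object is zero}. If $F$ has characteristic $\ell$ then $\one$ is bounded by (M5), so $\fP=0$ and its preimage is~$\fm_\ell$.

Assume now $\ell\in F^\times$. If $\ell=2$ and $-1$ is not a square in $F$, set $F'=F(\sqrt{-1})$ and $D=\cone(\rho)$. Otherwise set $F'=F$ and $D=\one$. In both cases $F'$ has finite $\ell$-cohomological dimension $e$, and $\re(D)$ is a shift of the module $I$ induced from the trivial Galois module $\F_\ell$ over~$F'$.

\emph{Case 1: $D\notin\fP$ and $\cone(\beta)\notin\fP$.} By (M3) and (M4), $\hom(\one,\cone(\beta)(n)[i])$ is $H^i(F,\mu_\ell^{\otimes n})$ for $n<i<n+\ell$, and zero otherwise. If $F'=F$ this vanishes for $n\geq e$. If $F'\neq F$, the sequence $0\to\F_2\to I\to\F_2\to0$ shows that $\rho\colon H^i(F,\F_2)\to H^{i+1}(F,\F_2)$ is bijective for $i>e$. Either way $\cone(\beta)\otimes D$ is bounded, and so $\fP=0$.

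\emph{Case 2: $D\notin\fP$ and $\cone(\beta)\in\fP$.} Then $\fP$ contains $\langle\cone(\beta)\rangle=\ker(\re)$. Suppose $\re(M)\neq0$. By Lemma~\ref{generation}, $\re(f_M)$ is zero on cohomology, so it factors through the truncation $\tau_{\leq-1}\re(N_M)$. Its $m$th tensor power then factors through a bounded complex $N$ in degrees $\leq-m$, and
\[
\hom(I,N\otimes I)=H^0(F',N\otimes I)=0\qquad\text{for }m>e.
\]
Hence $f_M^{\otimes m}\otimes D$ vanishes in $\T[\beta^{-1}]$. This gives $D\in\langle M,\cone(\beta)\rangle$ and therefore $M\notin\fP$. So $\fP=\ker(\re)$, whose preimage is~$\fe_\ell$.

\emph{Case 3: $D\in\fP$.} Then $\ell=2$ and $\fP$ comes from $\T[\rho^{-1}]$. Let $O$ be the ring of continuous $\F_2$-valued functions on the space of orderings of~$F$. Restriction to the real closures induces $H^*(F,\F_2)[\rho^{-1}]=O[\rho^{\pm1}]$ \cite[\S7]{scheiderer}, whence
\[
H^{*,*}(F;\F_2)[\rho^{-1}]=O[\beta,\rho^{\pm1}]
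\]
by (M4). The elements of $O$ whose cone is not in $\fP$ form a prime ideal \cite[\S5]{balmer-sss}, which corresponds to an ordering with real closure~$R$. So $\fP$ comes from the central localization of $\T[\rho^{-1}]$ at this prime ideal. Localizing turns the displayed ring into $\F_2[\beta,\rho^{\pm1}]$, so the localized category embeds fully faithfully into $\dtm(R;\F_2)[\rho^{-1}]$. By (T1) and Lemma~\ref{are-primes}, the preimage of $\fP$ is $\fr(s)$ or $\ft(s)$ for $s\colon\spec(R)\to\spec(F)$.
\end{proof}

\section{Reduction steps}
\label{sec:reduction}

We now prove the three assertions left open in Section~\ref{sec:main}. In the three Propositions below, $S$ is connected and of finite type over $\Z$, and $\dtm(-)$ stands for $\dtm(-;\Z)$.

\begin{pro}\label{exhaust}
Every prime $\fP$ of $\dtm(S)$ is of the form given in Definition~\ref{primes}.
\end{pro}
\begin{proof}
Say that $\fP$ \emph{comes from} an $S$-scheme $Y$ if it is in the image of $\spc(\dtm(Y))$. If $Y$ is noetherian and $Z\subset Y$ is closed with complement $U$, then $\dtm(Y)\to\dtm(Z)\times\dtm(U)$ detects nilpotence by Lemma~\ref{pointwise}. By (T1), a prime coming from $Y$ thus comes from $Z$ or from~$U$.

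Choose a minimal closed subscheme $Y\subset S$ from which $\fP$ comes. It is reduced and non-empty, and $\fP$ comes from each of its non-empty open subschemes. Let $U$ run through the affine open neighborhoods of a generic point $\eta$ of~$Y$. The fibers above $\fP$ in the spaces $\spc(\dtm(U))$ are non-empty, and compact Hausdorff for the constructible topology. So their limit is non-empty. By (M2) and (T3), $\fP$ comes from the residue field of $\eta$, and Proposition~\ref{field-primes} applies.
\end{proof}

\begin{pro}\label{constant}
The tt-ideals of Definition~\ref{primes} are prime. The primes $\fm_0(s)$ and $\fm_\ell(s)$ are independent of~$s$. The prime $\fe_\ell(s)$ only depends on the component of $s$ in $S[1/\ell]$, and $\fr(s)$, $\ft(s)$ only depend on its component in~$S_r$.
\end{pro}
\begin{proof}
By Lemma~\ref{are-primes} they are prime, and the first three only depend on a point of~$S$. In a connected noetherian scheme, any two points are linked by a chain of specializations and generizations, each of which is realized by a morphism from the spectrum of a discrete valuation ring~$V$. It therefore suffices to compare the two points of $V$, which we may take strictly henselian. For $\fm_0$ and $\fm_\ell$ we use that $\gr$ commutes with pullback to either point. If $\ell\in V^\times$ then $H^{*,*}(V;\F_\ell)[\beta^{-1}]=\F_\ell[\zeta^{\pm1}]$ is a graded field. So each object of $\dtm(V;\F_\ell)[\beta^{-1}]$ is a finite sum of shifts of the unit, and it vanishes at one point if and only if it vanishes at the other. This settles~$\fe_\ell$.

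For the remaining primes we use \cite[Theorem 35]{bachmann}: for noetherian schemes $Y$ of finite dimension, $\SH(Y)[\rho^{-1}]$ is equivalent to the category of sheaves of spectra on $Y_r$, compatibly with tensor products and pullback. The real spectrum of $\Z$ is a point. Hence $H\Z[\rho^{-1}]$ corresponds to a commutative ring spectrum $E$, and its pullback to $S$ corresponds to the constant sheaf $E_{S_r}$. After inverting $\rho$ twists become shifts. So for $M\in\dtm(S)$, the sheaf of modules $M[\rho^{-1}]$ lies in the thick subcategory generated by~$E_{S_r}$.

Such a sheaf is locally constant. Indeed, for two objects of this thick subcategory, the germs of morphisms at a point of $S_r$ are the morphisms between their stalks, as one checks on the generator. Thus $M[\rho^{-1}]$ is isomorphic, near any point, to the constant sheaf on its stalk. Its stalk at a real closed point $s$ is the $E$-module $s^*M[\rho^{-1}]$, whose isomorphism class therefore only depends on the component of~$s$. The rings $\F_2[\rho^{-1}]$ and $\F_2[\rho^{-1},\beta^{-1}]$ are defined over $\Z$ and correspond to fixed $E$-algebras. So this isomorphism class decides whether $M$ belongs to $\fr(s)$ and to~$\ft(s)$.
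\end{proof}

\begin{pro}\label{separate}
The primes $\fm_0$, $\fm_\ell$, $\fe_\ell(c)$, $\fr(d)$, $\ft(d)$ are pairwise distinct, and the specializations among them are those of Theorem~\ref{main}.(2).
\end{pro}
\begin{proof}
We first check that the specializations hold. The inclusions $\fm_\ell(s)\subset\fe_\ell(s)$, $\fm_2(s)\subset\fr(s)\subset\ft(s)$ and $\fe_2(s)\subset\ft(s)$ come from morphisms between the defining rings. A perfect complex of abelian groups which vanishes modulo $\ell$ also vanishes rationally. Applied to $\gr(s^*M)$ this gives $\fm_\ell\subset\fm_0$. Now let $s$ be a point with values in an algebraically closed field $F$, with $\ell\in F^\times$. The \'etale realization lifts to the $\ell$-adic realization $\dtm(F)\to\per(\Z_\ell)$ \cite[\S7.2]{cd-etale}. If $M\in\fe_\ell(s)$ then the $\ell$-adic realization of $s^*M$ vanishes by Nakayama's lemma. The kernel of $\dtm(F)\to\per(\Q_\ell)$ is a prime over $0$, hence equal to $\fm_0$ by Corollary~\ref{over-zero}. So $\fe_\ell(s)\subset\fm_0$.

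To separate the primes we construct open subsets. Let $c$ be a component of $S[1/\ell]$. Let $j\colon S[1/\ell]\to S$ be the inclusion, $i$ the closed immersion defined by $\ell$, and consider the ring $A=\F_\ell[\beta^{-1}]$ over~$S$. We have $i^*A=0$ by Lemma~\ref{bott}. As $j_*j^*A$ is an $A$-algebra, also $i^*j_*j^*A=0$, and so $A=j_*j^*A$ by (M1). In other words,
\[
H^{*,*}(S;\F_\ell)[\beta^{-1}]=H^{*,*}(S[1/\ell];\F_\ell)[\beta^{-1}].
\]
Hence there is a homogeneous multiple $x_c\in H^{*,*}(S;\F_\ell)$ of $\beta$ whose image in this ring is a power of $\beta$ times the idempotent of~$c$. By Lemma~\ref{mod-ell}, $\gamma_*\cone(x_c)$ belongs to one of our primes over $\ell$ exactly if $x_c$ is invertible in the ring defining that prime. Therefore
\begin{equation}\label{open-e}
U(\gamma_*\cone(x_c))\cap\supp(\cone(\ell))=\{\fe_\ell(c)\}\cup\{\ft(d)\mid\ell=2,\ d\mapsto c\}.
\end{equation}

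Let $d$ be a component of~$S_r$. It is open and closed, so by Bachmann's theorem it defines an idempotent in $H^{*,*}(S;\Z)[\rho^{-1}]$. Choose a homogeneous multiple $y_d\in H^{*,*}(S;\Z)$ of $\rho$ whose image is a power of $\rho$ times this idempotent. The primes $\fm_0$, $\fm_\ell$, $\fe_\ell(c)$ can be computed at algebraically closed points, where $\rho$ vanishes both rationally and modulo~$\ell$. Therefore
\begin{equation}\label{open-r}
U(\cone(y_d))=\{\fr(d),\ft(d)\}.
\end{equation}

The sets $\supp(\cone(\ell))$, \eqref{open-e} and \eqref{open-r} tell all the primes in the list apart. A generization of $\fm_0$ lies over $0$, and a generization of a prime over $\ell$ is $\fm_0$ or lies over~$\ell$. Since open sets are stable under generization, \eqref{open-e} and \eqref{open-r} exclude all specializations other than those already found.
\end{proof}

This completes the proof of Theorem~\ref{main}. For Artin--Tate motives we obtain the following. The spaces $\spc(\datm(F;\F_\ell))$ occurring in it are described in \cite[Theorem D]{ss} whenever $\ell\in F^\times$.

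\begin{cor}\label{artin-tate}
Let $F$ be a field. The tt-spectrum of $\datm(F;\Z)$ is the disjoint union of one point $\fm_0$ and closed subspaces $X_\ell\cong\spc(\datm(F;\F_\ell))$. The closure of $\fm_0$ is the image of $\spc(\dtm(F^{\mathrm{sep}};\Z))$. A subset is closed if and only if it meets each $X_\ell$ in a closed subset, and either contains the closure of $\fm_0$ or is contained in a finite union of the~$X_\ell$.
\end{cor}
\begin{proof}
There is one prime over $0$ by Corollary~\ref{over-zero}. By (T2), $\spc(\gamma^*)$ has image $X_\ell=\supp(\cone(\ell))$. By Lemma~\ref{mod-ell}, each $\supp(N)$ is the preimage of $\supp(\gamma_*N)$, so $\spc(\gamma^*)$ is a homeomorphism onto its image.

By Theorem~\ref{main}, all primes coming from $F^{\mathrm{sep}}$ are specializations of~$\fm_0$. Conversely, a specialization of $\fm_0$ lies in the support of the motive of each finite separable extension $L/F$, since this motive is rationally non-zero. By (T2) it comes from $\datm(L;\Z)$ for each~$L$. The compactness argument of Proposition~\ref{exhaust} shows that it comes from $\varinjlim_L\datm(L;\Z)=\dtm(F^{\mathrm{sep}};\Z)$. As before, the constructible topology is that of the one-point compactification of $\coprod_\ell X_\ell$, and the last statement follows from (T4).
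\end{proof}

\section{Nilpotence in motivic cohomology and $K$-theory}
\label{sec:nilpotence}

Knowing the generic points of the tt-spectrum, we can read off the nilpotent elements in motivic cohomology.

\begin{cor}\label{motivic-nil}
Let $S$ be a connected scheme and $x\in H^{i,n}(S;\Z)$ with $(i,n)\neq(0,0)$. Then $x$ is nilpotent if and only if its image in $H^{i,n}(R;\F_2)$ vanishes for every point of $S$ with values in a real closed field~$R$. In particular, if $S_r=\emptyset$ then $x$ is nilpotent.
\end{cor}
\begin{proof}
The element $x$ is nilpotent if and only if $\dtm(S;\Z)[x^{-1}]=0$, that is, if the open set $U(\cone(x))$ is empty. By Theorem~\ref{main} this means that it contains neither $\fm_0$ nor any~$\ft(d)$. It does not contain $\fm_0$, by Lemma~\ref{gr}. It contains $\ft(s)$ exactly if $s^*x$ is invertible in $\F_2[\beta^{\pm1},\rho^{\pm1}]$, and a bihomogeneous element of this ring is either invertible or zero.
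\end{proof}

We write $KH$ for homotopy $K$-theory. It agrees with $K$-theory on regular noetherian schemes.

\begin{thm}\label{nishida}
For every scheme $X$ and every $n\neq0$, all elements of $KH_n(X)$ are nilpotent.
\end{thm}
\begin{proof}
The theory $KH$ is continuous, so we may assume $X$ of finite type over~$\Z$. It is then represented by the ring $\mathrm{KGL}\in\SH(X)$, which is compatible with pullback~\cite{cisinski}. By Lemma~\ref{pointwise} we are reduced to $x\in K_n(F)$ for a finitely generated field~$F$. We may assume $n>0$, as the group is zero otherwise.

The Chern character is a ring isomorphism $K_*(F)\otimes\Q\cong\oplus_jH^{2j-*,j}(F;\Q)$ \cite[\S14.2]{cd}. The finitely many components of $x$ are killed by $\gr$, so they are nilpotent by Theorem~\ref{rational}. They commute up to sign, hence a power of $x$ is torsion. Passing to this power and then to its primary components, we may assume that $n$ is even and $\ell^ax=0$. By (M5) we may also assume $\ell\in F^\times$.

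Consider the $E_\infty$-ring $E=K(F)[x^{-1}]$. We have to show $E=0$. Since $\ell^a=0$ in $\pi_0E$, it is enough to show $E/\ell=0$. Let $L_1$ denote localization with respect to $\ell$-local complex $K$-theory, which is smashing. An $E_\infty$-ring with trivial rationalization is $K(1)$-acyclic \cite[2.1]{mnn}, so $L_1(E/\ell)=0$. On the other hand, $F$ has finite virtual $\ell$-cohomological dimension. The Quillen--Lichtenbaum theorem (see \cite[1.2]{cm}) then says that the fiber of the $K(F)$-linear map
\[
K(F)/\ell\to L_1(K(F)/\ell)
\]
has no homotopy in large degrees. As $x$ has positive degree, inverting it kills this fiber. Hence $E/\ell=L_1(E/\ell)=0$.
\end{proof}

\begin{rmk}\label{singular}
One cannot replace $KH$ by $K$ in Theorem~\ref{nishida}. Let $A=\Q[x,y]/(x,y)^2$, with maximal ideal~$V$. The Dennis trace and the augmentation give ring morphisms
\[
K_*(A)\to HH_*(A)\to\mathrm{Tor}^A_*(\Q,\Q)=\oplus_mV^{\otimes m},
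\]
where the target carries the shuffle product. By Goodwillie's theorem~\cite{goodwillie}, the image of $K_4(A,V)\otimes\Q$ in $HH_4(A)$ is the image of Connes' operator on $HC_3(A,V)$. Applying this operator to the cycle $x\otimes x\otimes y\otimes y$, we find that a non-zero multiple of
\[
w=xxyy-xyyx+yyxx-yxxy
\]
comes from $K_4(A)$. The graded dual of the shuffle algebra is the tensor Hopf algebra on primitive elements $a,b$ of degree~$1$, dual to $x,y$. The element $u=a^2+b^2$ is primitive of even degree, so pairing with $\exp(u)$ is a ring morphism to~$\Q$. It takes $w$ to $\pm1$. Thus $K_4(A)$ contains an element which is not nilpotent.
\end{rmk}

\end{document}
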